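# A Lefschetz theorem for overconvergent isocrystals without Frobenius structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be an overconvergent isocrystal on a smooth quasi-projective variety over a perfect field. We prove that $M$ keeps its monodromy group on every smooth complete intersection curve of large degree. We assume no Frobenius structure, no tameness, and no transversality at infinity. The degree bound is explicit in terms of the ramification of $M$ and does not depend on its rank. In particular, the Lefschetz theorem of Abe and Esnault holds over every perfect field, as conjectured by Abe and by Kedlaya.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p>0$. Let $V$ be a complete discrete valuation ring with residue field $k$, uniformizer $\pi$, and fraction field $K$ of characteristic $0$. A variety is a separated $k$-scheme of finite type.

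We write $\mathrm{Isoc}^\dagger(X)$ for the category of all overconvergent isocrystals on $X/K$, with no Frobenius condition. We write $\mathrm{Sub}(M)$ for the set of subobjects of $M$, and $\langle M\rangle$ for the full subcategory generated by $M$ under sums, tensor products, duals and subquotients.

Let $X$ be connected and $Y$ nonempty. A morphism $\varphi:Y\to X$ **preserves the monodromy of $M$** if
$$\mathrm{Sub}(N)\longrightarrow \mathrm{Sub}(\varphi^*N)\quad\text{is bijective for all }N\in\langle M\rangle .$$
In that case $\langle M\rangle\to\langle\varphi^*M\rangle$ is an equivalence, so the Tannakian monodromy groups agree and irreducibility is preserved. The same then holds with Frobenius structures and $\overline{\mathbb Q}_p$-coefficients (Lemma 2.1).

### Previous results

- For $k$ **finite**, Abe and Esnault [AE, Thm. 3.10] proved that an irreducible overconvergent $F$-isocrystal on a smooth variety stays irreducible on some curve through prescribed closed points. In the first version of their paper, the points had to lie in a certain dense open set. Their proof uses the Langlands correspondence and $\ell$-adic companions. See [DA1] for the statement about monodromy groups.
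- For $k$ algebraically closed, D'Addezio [DA2, Thm. 4.4.3] found a curve preserving the monodromy of a **docile** $F$-isocrystal. Docile means that it has a logarithmic extension with nilpotent residues to a smooth projective compactification with simple normal crossing boundary. He builds on the tame case of [AE], which concerns complete intersection curves transversal to the boundary.

Abe [Ab, Conj. 4.4.2] and Kedlaya [K3, §5] conjectured that, over any perfect field, an irreducible overconvergent $F$-isocrystal stays irreducible on a suitable curve. Without Frobenius structure, Esnault and Shiho [ESh, §6] state the expectation that an irreducible isocrystal on a smooth projective variety stays irreducible on some ample divisor, and they prove a very weak form of it. For étale coefficients with bounded ramification, see [KS], [ESr], [HT].

### New results

We measure ramification by radii of convergence. An object $N\in\mathrm{Isoc}^\dagger(\mathbb A^n)$ is a vector bundle with connection on a polydisc $D(s_0)=\{|u_i|\le s_0\}$, for some $s_0>1$. Write its module of sections as a direct summand of a free module. For $1\le s\le s_0$, let $|\cdot|_s$ be the resulting Gauss norm. Put
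$$r(N,s)=\sup\Big\{r\le 1:\ \big|\partial^Iv/I!\big|_s\,r^{|I|}\to0\text{ for all sections }v\Big\},$$
$$\beta(N)=\limsup_{s\to1^+}\frac{-\log r(N,s)}{\log s}.$$
Thus $r(N,s)$ is the generic radius of convergence, truncated at $1$. The number $\beta(N)$ is always finite (Lemma 5.1).

Let $\overline X\subset\mathbb P^\ell_k$ be closed and geometrically integral, of dimension $n\ge2$. Let $X\subset\overline X$ be a smooth dense open subset. For a form $h$, write $\overline X_h=\overline X\setminus V(h)$. By [K1, Thm. 1], there is a form $h$ of some degree $m\geq1$ such that $U=\overline X_h$ is nonempty, lies in $X$, and admits a finite étale map
$$f=(F_1/h^a,\dots,F_n/h^a):U\to\mathbb A^n .$$
Here $a\ge1$ and the $F_j$ are forms of degree $am$. We fix such a choice. It involves no isocrystal.

A *complete intersection curve of degrees $d_1,\dots,d_{n-1}$* is a one-dimensional scheme $\overline C=\overline X\cap V(g_1,\dots,g_{n-1})$, where $g_i$ is a form of degree $d_i\ge1$.

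**Theorem A.** *Let $M\in\mathrm{Isoc}^\dagger(X)$ and put $\beta=\beta(f_*(M|_U))$. Let $\overline C$ be any smooth complete intersection curve with*
$$\min_i d_i>m\,\big(a(\beta+1)+1\big).$$
*Then $C=\overline C\cap X$ is dense in $\overline C$, and $C\to X$ preserves the monodromy of $M$.*

So a single curve works for all $M$, of all ranks, for which $\beta$ is below a given bound. The hypotheses are stable under extension of $V$, so the same curve also preserves geometric monodromy. For $X=\mathbb A^n\subset\mathbb P^n$ the condition reads $\min d_i>\beta(M)+2$.

**Corollary B.** *Let $X$ be any smooth geometrically connected variety of positive dimension. Let $M\in\mathrm{Isoc}^\dagger(X)$, and let $S\subset X$ be a finite set of closed points. There are a smooth geometrically connected curve $C$ over $k$ and a morphism $C\to X$, through which $S\to X$ factors, that preserves the monodromy of $M$. If $X$ is quasi-projective, $C\to X$ can be taken to be a closed immersion.*

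*In particular, an irreducible overconvergent isocrystal, or an irreducible overconvergent $F$-isocrystal, stays irreducible on such a curve.*

This removes both the finite field and the Frobenius structure from the theorem of Abe and Esnault, and it proves the conjecture of Abe and Kedlaya.

On a projective variety, neither a degree bound nor smoothness of the section is needed.

**Theorem C.** *Let $X\subset\mathbb P^\ell_k$ be smooth, projective and geometrically connected, of dimension $n\ge2$. Let $Y\subset X$ be an ample effective divisor, or an intersection of $X$ with $c\le n-1$ hypersurfaces that has dimension $n-c$. Then $Y\to X$ preserves the monodromy of every convergent isocrystal on $X$.*

This confirms the expectation of Esnault and Shiho for convergent isocrystals, for every ample divisor.

Section 7 shows that the inequality $d>\beta(M)+2$ on $\mathbb A^2$ is sharp for every $p$. It also shows that Corollary B fails for isocrystals that are only convergent.

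### Method

A subobject on $C$ is a subbundle on a tube around $C$. Near infinity, the Taylor isomorphism transports it to a wider region. If the degree of $C$ is large compared with the ramification, the two regions form a Hartogs figure whose hull is a strict neighbourhood of a lift of $U$. The subbundle then extends to the hull.

Extending from a neighbourhood of an ample subvariety is Grothendieck's approach to Lefschetz theorems. The analytic step is a variant of E. E. Levi's extension theorem, whose rigid analogues are due to Bartenwerfer and Lütkebohmert (see [Lü]). We prove the variant we need. No weights, companions or semistable reduction theorem are used.

## 2. Preliminaries

### 2.1. Subobjects

Pullback of isocrystals is exact and preserves ranks, and ranks are locally constant. Applying this to the image of $L\to N/L'$ gives the first of the following two facts.

**(F1)** Suppose that the image of $\varphi:Y\to X$ meets every connected component of $X$. For $L,L'\in\mathrm{Sub}(N)$, one has $L\subset L'$ if and only if $\varphi^*L\subset\varphi^*L'$. In particular, $\mathrm{Sub}(N)\to\mathrm{Sub}(\varphi^*N)$ is injective.

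**(F2)** (Kedlaya [K2, Prop. 5.3.1].) If $X$ is smooth, $U\subset X$ is dense and open, and $N\in\mathrm{Isoc}^\dagger(X)$, then every subobject of $N|_U$ in $\mathrm{Isoc}^\dagger(U)$ extends to a subobject of $N$. No Frobenius structure is required.

**Lemma 2.1.** *Let $\varphi:Y\to X$ be a morphism, with $X$ connected and $Y$ nonempty.*

1. *If $\mathrm{Sub}(N)\to\mathrm{Sub}(\varphi^*N)$ is bijective, the same holds for every subquotient of $N$.*
2. *If $\varphi$ preserves the monodromy of $M$, then $\langle M\rangle\to\langle\varphi^*M\rangle$ is an equivalence.*
3. *Suppose in (2) that $M$ carries a Frobenius structure, or coefficients in an algebraic extension of $K$, or both. Then the bijection on subobjects and the equivalence also hold in the category of objects with this structure.*

*Proof.* (1) Subobjects of $N_2/N_1$ are the subobjects of $N$ lying between $N_1$ and $N_2$. Now use (F1).

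(2) The functor is faithful by (F1), and it is essentially surjective because subquotients lift. The graph of a morphism $\varphi^*N\to\varphi^*N'$ lifts to some $\Gamma\subset N\oplus N'$. The projection $\Gamma\to N$ is an isomorphism, since its pullback is. Hence the morphism lifts.

(3) Each object and each subobject is defined over a finite extension of $K$. It is an isocrystal with an action of that extension and, possibly, a Frobenius structure. Every object generated by $M$ in this category has its underlying isocrystal in $\langle M\rangle$. Its subobjects are the subisocrystals stable under the extra structure. By (F1), stability can be tested on $Y$. The proof of (2) now applies again. ∎

### 2.2. Tubes

We recall Berthelot's description of isocrystals ([Be, §2], [LS]). Analytic spaces are rigid analytic spaces over $K$, and the radii of closed discs and tubes lie in $|\pi|^{\mathbb Q}$. We lift forms over $k$ to forms over $V$ without changing their names.

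Let $P=\mathbb P_K^{\ell,\mathrm{an}}$. Normalize the homogeneous coordinates of points by $\max|x_i|=1$. For a form $g$ and points $x,y\in P$, put
$$|g|(x)=|g(x)|,\qquad \delta(x,y)=\max_{i,j}|x_iy_j-x_jy_i| .$$
For a closed subscheme $Y\subset\mathbb P^\ell_k$ with equations $q_j$, put
$$\delta(x,Y)=\max\big(|\pi|,\ \max_j|q_j|(x)\big).$$

These quantities measure congruences. Let $\mathcal O$ be the valuation ring of $\overline K$, and let $c\in\mathcal O$ with $|\pi|\le|c|<1$. Then $\delta(x,y)\le|c|$ means that $x$ and $y$ have the same image in $\mathbb P^\ell(\mathcal O/c)$. Likewise, $\delta(x,Y)\le|c|$ means that the image of $x$ lies in $Y(\mathcal O/c)$. The tube of $Y$ is $]Y[\,=\{x:\delta(x,Y)<1\}$.

Fix $\eta=|\pi|^{1/2}$ and a form $h$ of degree $m\ge1$. For $\lambda,r<1$, define
$$T_Y(\lambda)=\{x\in P:\ \delta(x,Y)\le\eta,\ |h|(x)\ge\lambda\},$$
$$W_Y(\lambda,r)=\{(x,y)\in T_Y(\lambda)^2:\ \delta(x,y)\le r\}.$$

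Every strict neighbourhood of $]Y_h[$ in $]Y[$ contains $T_Y(\lambda)$ for $\lambda$ close to $1$. The same holds for $W_Y(\lambda,\eta)$ and the diagonal embedding of $Y$. So, for $\lambda$ close to $1$, an object $N\in\mathrm{Isoc}^\dagger(Y_h)$ gives:

- a vector bundle $N$ with integrable connection $\nabla$ on $T_Y(\lambda)$;
- a Taylor isomorphism $\varepsilon:p_2^*N\to p_1^*N$ on $W_Y(\lambda,\eta)$.

A subisocrystal gives a subbundle stable under $\nabla$ and $\varepsilon$. Restricting $N$ to a closed subscheme corresponds to restricting these data. If $N$ comes from a convergent isocrystal on $Y$, then the bundle is defined on all of $]Y[$.

**Definition 2.2.** Let $b\ge1$ be rational. An object $N\in\mathrm{Isoc}^\dagger(\overline X_h)$ is **$b$-bounded** if, for all $\lambda$ close to $1$, the isomorphism $\varepsilon$ extends from $W_{\overline X}(\lambda,\eta)$ to an isomorphism of vector bundles $p_2^*N\to p_1^*N$ on $W_{\overline X}(\lambda,\lambda^b)$.

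Sums, tensor products and duals of $b$-bounded objects are $b$-bounded.

### 2.3. Lifts

Suppose that $U=\overline X_h$ is smooth and nonempty. Let $B$ be the coordinate ring of the smooth affine $V$-scheme $\mathbb P^\ell_V\setminus V(h)$. It is generated by the functions $\xi_\mu=\mu/h$, where $\mu$ runs over the monomials of degree $m$. On $P$ we have $\max_\mu|\xi_\mu|=1/|h|$.

Choose a smooth weakly complete $V$-algebra $A$ lifting $\mathcal O(U)$. The surjection $B\to\mathcal O(U)$ lifts to a surjection $B^\dagger\to A$ [vdP, §2]. For $\rho>1$ close to $1$, a finite set of generators of its kernel defines a closed subspace
$$U_\rho\subset\{x\in P:\ |h|(x)\ge1/\rho\}.$$
Define $U_1$ in the same way. For $\rho$ close to $1$, the space $U_\rho$ is a smooth affinoid of pure dimension $n$. We have $A_K=\varinjlim_{\rho\to1^+}\mathcal O(U_\rho)$. Moreover,
$$U_\rho\subset T_{\overline X}(1/\rho)\quad\text{for }\rho\text{ close to }1.\tag{2.1}$$

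To see (2.1), choose equations $q_j$ of $\overline X$ of a common degree $\nu m$. In $A$ we can write $q_j/h^\nu=\pi a_j$. As $\rho\to1$, the supremum norm of $a_j$ on $U_\rho$ tends to a limit that is at most $1$. Hence $|q_j|\le|q_j/h^\nu|\le\eta$ on $U_\rho$ for $\rho$ close to $1$.

Restricting the bundle $N$ to the spaces $U_\rho$ gives its Monsky–Washnitzer realization, a finite projective $A_K$-module with overconvergent connection. Indeed, the two realizations are compared on the product of $P$ and a lift of $U$, and one pulls this comparison back along the graph of $U_\rho\to P$.

The Monsky–Washnitzer realization is an equivalence of categories [Be, §2.5]. A $\nabla$-stable submodule is again overconvergent, because submodules of finite modules over affinoid algebras are closed. Therefore:

**(F3)** A $\nabla$-stable subbundle of $N$ on some $U_\rho$, with $\rho>1$, defines a subobject of $N$ in $\mathrm{Isoc}^\dagger(U)$.

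## 3. A Hartogs lemma for subbundles

Let $z=(z_1,\dots,z_{n-1})$, and let $\sigma_1\le\sigma$ and $r$ be radii. Put
$$\Delta=\{|z_i|\le\sigma,\ |t|\le r\},\qquad \Delta_1=\Delta\cap\{|z_i|\le\sigma_1\},\qquad\Delta_2=\Delta\cap\{|t|=r\},$$
and $\Delta_{12}=\Delta_1\cap\Delta_2$. Let $R,R_1,R_2,R_{12}$ be the corresponding rings of functions. They are domains, and the restriction maps are injective.

**Lemma 3.1.** *Let $E$ be a finite projective $R$-module. Let $L_1\subset E\otimes R_1$ and $L_2\subset E\otimes R_2$ be direct summands that agree over $R_{12}$. Then*
$$\operatorname{rank}_R(E\cap L_1)=\operatorname{rank}_{R_1}L_1 .$$

*Proof.* The module $E\cap L_1$ is the kernel of $E\to(E\otimes R_1)/L_1$. Its formation therefore commutes with finite extension of $K$. After such an extension and a rescaling, we may assume $\sigma=r=1$.

Since $L_1$ is saturated, it suffices to show that the subspace $L_1\otimes\operatorname{Frac}R_1$ of $E\otimes\operatorname{Frac}R_1$ is defined over $\operatorname{Frac}R$. This can be tested on Plücker coordinates. Taking an exterior power, we may assume that $L_1$ and $L_2$ have rank one. Adding a complement to $E$, we may assume that $E=R^q$.

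*A normalized generator of $L_2$.* The ring $V\langle z,t,t^{-1}\rangle$ is regular and $\pi$-adically complete. Its reduction $k[z,t,t^{-1}]$ has trivial Picard group. By completeness its own Picard group is trivial, and by regularity so is that of its localization $R_2$. Hence $L_2=R_2\,l$ for some vector $l=(l_1,\dots,l_q)$.

As $L_2$ is a direct summand, some linear form with coefficients in $R_2$ takes the value $1$ on $l$. The subring $R[t^{-1}]$ is dense in $R_2$, and $R_2^\times$ is open. Approximate this linear form and multiply by a power of $t$. This gives a linear form $\phi$ with coefficients in $R$ such that $\phi(l)\in R_2^\times$. Rescale $l$ so that $\phi(l)=1$.

Take $0\ne l'\in L_1$. Over $R_{12}$, the vector $l'$ is a multiple of $l$. Thus $l'=\gamma\, l$, where $\gamma=\phi(l')$ is a nonzero element of $R_1$. In particular $\gamma l_i\in R_1$ for all $i$. It remains to show that each $l_i$ lies in $\operatorname{Frac}R$.

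*Levi's argument.* Fix $i$ and write $l_i=\sum_{j\in\mathbb Z}c_jt^j$ with $c_j\in K\langle z\rangle$. Let $F$ be the completion of $K(z)$ for the Gauss norm of radius $\sigma_1$. We have
$$K\langle z\rangle\subset F,\qquad R_1\subset F\langle t\rangle,\qquad R_{12}\subset F\langle t,t^{-1}\rangle .$$
By Weierstrass preparation, $\gamma$ is a unit of $F\langle t\rangle$ times a nonzero polynomial $\sum_{\nu=0}^{D}P_\nu t^\nu$. Since $\gamma l_i\in F\langle t\rangle$, we obtain
$$\sum_{\nu=0}^{D}P_\nu\,c_{j-\nu}=0\qquad\text{for all }j<0 .$$
This is a linear system in $D+1$ unknowns with coefficients in the domain $K\langle z\rangle$. It has a nonzero solution in $F$. Hence it has one in $\operatorname{Frac}K\langle z\rangle$, and, after clearing denominators, a nonzero solution $(Q_\nu)$ in $K\langle z\rangle$.

Put $Q=\sum Q_\nu t^\nu\in R$. Then $Ql_i\in R_2$ contains no negative powers of $t$, so $Ql_i\in R$. ∎

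## 4. Extending subobjects from a curve

In this section, $h$ is any form of degree $m\ge1$ such that $U=\overline X_h$ is smooth and nonempty. Let $\overline C=\overline X\cap V(g_1,\dots,g_{n-1})$ be a complete intersection curve, and put $d=\min d_i$.

**Lemma 4.1.** *If $\overline C$ is smooth and $d>m$, then $\overline C\cap V(h)$ is finite.*

*Proof.* At points of $\overline C$, the tangent spaces of $\overline X$ have dimension at most $n$. So $\overline X$ is smooth there, and the $g_i$ form a regular sequence.

Suppose that $h$ vanishes on a component $C_0$ of $\overline C$, with ideal sheaf $\mathcal I\subset\mathcal O_{\overline X}$. Since $\overline X$ is integral, there is a largest $j\ge1$ with $h\in H^0(\mathcal I^j(m))$. Then $h$ gives a nonzero section of
$$(\mathcal I^j/\mathcal I^{j+1})(m)=\mathrm{Sym}^j\Big(\bigoplus_i\mathcal O_{C_0}(-d_i)\Big)(m).$$
This is a sum of line bundles of negative degree, which is a contradiction. ∎

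**Proposition 4.2.** *Suppose that $\overline C\cap V(h)$ is finite. Let $N\in\mathrm{Isoc}^\dagger(U)$, and let $L$ be a subobject of $N|_{\overline C_h}$. Assume one of the following.*

- *(i) The curve $\overline C$ is smooth, $N$ is $b$-bounded, and $d>bm$.*
- *(ii) $N$ comes from a convergent isocrystal on $\overline X$, and $L$ comes from a subobject of its restriction to $\overline C$.*

*Then $L$ is the restriction of a subobject of $N$.*

*Proof.* **Step 1: a finite map to a polydisc.** Choose a form $\tau$ of degree $em$, for some $e\ge1$, that has no zero on $\overline C\cap V(h)$. Put
$$z_i=g_i^m/h^{d_i},\qquad t=\tau/h^e,\qquad w(x)=1/|h|(x).$$
Fix $\rho_0>1$ so that the assertions of §2.3 hold for all $\rho\le\rho_0$.

The forms $h,\tau,g_1,\dots,g_{n-1}$ have no common zero on $\overline X$. So at each point of $U_{\rho_0}$, one of them has absolute value $1$. We also have $|t|=|\tau|w^e$ and $|z_i|=|g_i|^mw^{d_i}$. It follows that
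$$w=\max\Big(1,\ |t|^{1/e},\ \max_i|z_i|^{1/d_i}\Big)\quad\text{on }U_{\rho_0}.\tag{4.1}$$

Choose a rational $\theta>0$, with $\theta<d-bm$ in case (i) and $\theta<d$ in case (ii). Choose $\rho\in(1,\rho_0)$ and put $\lambda=1/\rho$. We take $\rho$ so close to $1$ that the data of §2.2 for $N$ and $L$ exist for this $\lambda$. In case (i), we also require that $\eta<\lambda^b$ and that the extension in Definition 2.2 exists.

Take $\Delta,\Delta_1,\Delta_2,\Delta_{12}$ as in §3, with
$$\sigma=\rho^\theta,\qquad\sigma_1=\eta^m,\qquad r=\rho^e .$$
Let $\Omega,\Omega_1,\Omega_2,\Omega_{12}$ be their inverse images in $U_{\rho_0}$ under $(z,t)$. By (4.1),
$$U_{\rho'}\subset\Omega\subset U_\rho,\qquad\text{where }\rho'=\rho^{\theta/\max d_i}>1.\tag{4.2}$$

The affinoid $\Omega$ is a closed subspace of $\Delta\times\{|\xi_\mu|\le\rho_0\}$, and $|\xi_\mu|\le\rho<\rho_0$ on $\Omega$. Thus $\Omega$ is relatively compact in itself over $\Delta$. The map $\Omega\to\Delta$ is therefore a proper map of affinoids, hence finite [BGR, §9.6]. Both spaces are smooth of pure dimension $n$, so the map is also flat.

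By (2.1), the bundle $N$ is defined on $\Omega$. Hence $E=N(\Omega)$ is a finite projective $R$-module, and $N(\Omega_*)=E\otimes_RR_*$ for $*\in\{1,2,12\}$.

**Step 2: the subbundle on $\Omega_1$.** On $\Omega_1$ we have $|g_i|^m\le|z_i|\le\eta^m$. Together with (2.1), this gives $\Omega_1\subset T_{\overline C}(\lambda)$. So $L$ restricts to a $\nabla$-stable subbundle $L_1$ of $N|_{\Omega_1}$.

**Step 3: the subbundle on $\Omega_2$.** We construct a subbundle $L_2$ of $N|_{\Omega_2}$ that agrees with $L_1$ on $\Omega_{12}$. On $\Omega_2$ we have $w=\rho$ by (4.1). Hence, for $x\in\Omega_2$,
$$|h|(x)=\lambda,\qquad|\tau|(x)=1,\qquad\delta(x,\overline C)\le\kappa:=\max\big(\eta,\lambda^{(d-\theta)/m}\big)<1.\tag{4.3}$$

In case (ii), the subbundle $L$ is defined on $]\overline C[$, which contains $\Omega_2$. We take $L_2$ to be its restriction.

In case (i), we have $\kappa<\lambda^b\le\lambda$. We use the smoothness of $\overline C$ to move $\Omega_2$ into the thin tube of $\overline C$.

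Let $\mathcal A$ be the ring of functions on $\Omega_2$ of supremum norm at most $1$. It is $\pi$-adically complete, because $\Omega_2$ is reduced. Let $B'$ be the coordinate ring of $\mathbb P^\ell_V\setminus V(\tau)$. Let $I\subset B'$ be the ideal of $\overline C_\tau$; it contains $\pi$. Since $|\tau|=1$ on $\Omega_2$, the inclusion $\Omega_2\subset P$ defines a homomorphism $\alpha:B'\to\mathcal A$.

Put $J=\alpha(I)\mathcal A$. At a point $x\in\Omega_2$, every element of $J$ has absolute value at most $\delta(x,\overline C)\le\kappa$. Thus $J/\pi\mathcal A$ is a nilpotent ideal.

Since $B'/I$ is smooth over $k$, the map $B'/I\to\mathcal A/J$ lifts to a map $B'/I\to\mathcal A/\pi$. Since $B'$ is smooth over $V$, the composite $B'\to\mathcal A/\pi$ lifts to a homomorphism $\alpha':B'\to\mathcal A$. By construction,
$$\alpha'(I)\subset\pi\mathcal A,\qquad\alpha'\equiv\alpha\pmod J .$$
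So $\alpha'$ defines a morphism $y:\Omega_2\to P$ with
$$\delta(y(x),\overline C)=|\pi|,\qquad\delta(x,y(x))\le\delta(x,\overline C).\tag{4.4}$$

Since $\delta(x,y(x))<\lambda=|h|(x)$, we have $|h|(y(x))=\lambda$. From (4.3), (4.4) and Step 2 we conclude:

- $y$ maps $\Omega_2$ into $T_{\overline C}(\lambda)$, where $L$ is defined;
- $(\mathrm{id},y)$ maps $\Omega_2$ into $W_{\overline X}(\lambda,\lambda^b)$;
- $(\mathrm{id},y)$ maps $\Omega_{12}$ into $W_{\overline C}(\lambda,\eta)$.

Pulling back the extended Taylor isomorphism along $(\mathrm{id},y)$ gives an isomorphism $y^*N\to N|_{\Omega_2}$. Let $L_2$ be the image of $y^*L$. On $W_{\overline C}(\lambda,\eta)$, the extended isomorphism is $\varepsilon$, which respects $L$. Hence $L_2=L_1$ on $\Omega_{12}$.

**Step 4: extension to $\Omega$.** Identify $L_1$ and $L_2$ with their modules of sections. They are direct summands of $E\otimes R_1$ and $E\otimes R_2$. By Lemma 3.1, the rank of $L'=E\cap L_1$ over $R$ equals the rank of $L_1$ over $R_1$.

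By its definition, $L'$ is an $\mathcal O(\Omega)$-submodule of $E$. It is $\nabla$-stable, because $L_1$ is. A coherent module with connection on a smooth rigid space in characteristic $0$ is locally free. Applying this to $E/L'$ shows that $L'$ is a direct summand of $E$.

Thus $L'\otimes R_1\subset L_1$ are direct summands of $E\otimes R_1$ of the same rank. They are therefore equal, that is, $L'|_{\Omega_1}=L_1$.

**Step 5: conclusion.** By (4.2) and (F3), $L'$ defines a subobject of $N$ in $\mathrm{Isoc}^\dagger(U)$.

Let $c$ be a closed point of $\overline C_h$. By smoothness of the lift, $c$ lifts to a point $x\in U_1$ defined over an unramified extension of $K$. Then $|h|(x)=1$ and $|g_i|(x)\le|\pi|$, so $x\in\Omega_1$. By Step 4, $L$ and $L'$ have the same fibre at $x$. Hence they have the same restriction to $c$. This holds for every $c$, so $L'|_{\overline C_h}=L$ by (F1). ∎

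## 5. The radius of the Taylor isomorphism

**Lemma 5.1.** *For every $N\in\mathrm{Isoc}^\dagger(\mathbb A^n)$, the number $\beta(N)$ is finite.*

*Proof.* Let $v$ be a section of $N$ on $D(s_0)$, and put $v_I=\partial^Iv/I!$. The operators $\partial_i$ are bounded for $|\cdot|_{s_0}$, and $|I!|\ge|p|^{|I|}$. So there is a $\beta_0\ge0$, independent of $v$, such that
$$|v_I|_{s_0}=O\big(s_0^{\beta_0|I|}\big).$$
Since $N$ is convergent, we also have $|v_I|_1=O(r_1^{-|I|})$ for every $r_1<1$.

The function $\log|v_I|_s$ is convex in $\log s$. For $s=s_0^\gamma$ with $0\le\gamma\le1$, this gives
$$|v_I|_s\le|v_I|_1^{1-\gamma}\,|v_I|_{s_0}^{\gamma}=O\big((r_1^{-1}s^{\beta_0})^{|I|}\big).$$
Letting $r_1\to1$, we get $r(N,s)\ge s^{-\beta_0}$. Hence $\beta(N)\le\beta_0$. ∎

**Lemma 5.2.** *Let $f=(F_j/h^a)_j:\overline X_h\to\mathbb A^n$ and $N\in\mathrm{Isoc}^\dagger(\mathbb A^n)$. Then $f^*N$ is $b$-bounded for every rational $b>a(\beta(N)+1)+1$.*

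*Proof.* Let $r<r(N,s)$, and consider the polydisc
$$Z(s,r)=\{(u,u'):\ |u_i|\le s,\ |u_i'-u_i|\le r\}.$$
The Taylor series
$$\varepsilon_N(p_2^*v)=\sum_I p_1^*(\partial^Iv/I!)\,(u'-u)^I$$
converges on $Z(s,r)$ and defines a map $p_2^*N\to p_1^*N$. This map is an isomorphism, with inverse obtained by exchanging $u$ and $u'$. Indeed, the required identities hold formally along the diagonal, hence on the whole polydisc.

The lifted forms define a map $\tilde f$ from $\{|h|\ge\lambda\}$ to $D(s)$, where $s=\lambda^{-a}$. On $T_{\overline X}(\lambda)$, the isocrystal $f^*N$ is realized by $\tilde f^*N$, with Taylor isomorphism $(\tilde f\times\tilde f)^*\varepsilon_N$.

Let $(x,y)\in W_{\overline X}(\lambda,\lambda^b)$. Choose normalized coordinates with $|x_i-y_i|\le\lambda^b$. Since $b>1$, we have $|h(x)|=|h(y)|\ge\lambda$. Therefore
$$\left|\frac{F_j(x)}{h(x)^a}-\frac{F_j(y)}{h(y)^a}\right|\le\max\left(\frac{|F_j(x)-F_j(y)|}{|h(x)|^a},\ \left|h(x)^{-a}-h(y)^{-a}\right|\right)\le\lambda^{b-a-1}.$$

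Choose $\beta'>\beta(N)$ with $b-a-1>a\beta'$. For $\lambda$ close to $1$,
$$\lambda^{b-a-1}<\lambda^{a\beta'}=s^{-\beta'}\le r(N,s).$$
So $\tilde f\times\tilde f$ maps $W_{\overline X}(\lambda,\lambda^b)$ into $Z(s,\lambda^{b-a-1})$, where $\varepsilon_N$ is an isomorphism. Its pullback is the required extension. ∎

## 6. Proofs of the main results

We will use the connectedness theorem: the intersection of a geometrically irreducible projective variety of dimension $n$ with at most $n-1$ hypersurfaces is geometrically connected. This is [FL, Thm. 2.1], applied after a Veronese embedding.

**Proof of Theorem A.** Put $d=\min d_i$. Choose a rational $b$ with
$$a(\beta+1)+1<b<d/m .$$
Then $d>m$, so $\overline C\cap V(h)$ is finite by Lemma 4.1. In particular $\overline C_h$, and hence $C$, is dense in $\overline C$.

By Lemma 5.2, the isocrystal $M'=f^*f_*(M|_U)$ is $b$-bounded. Since $f$ is finite étale, $M|_U$ is a quotient of $M'$.

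Let $N\in\langle M\rangle$. Then $N|_U$ is a subquotient of a finite sum of objects $M'^{\otimes i}\otimes(M'^\vee)^{\otimes j}$, and such a sum is $b$-bounded. By Proposition 4.2(i), (F1) and Lemma 2.1(1), the map
$$\mathrm{Sub}(N|_U)\to\mathrm{Sub}(N|_{\overline C_h})$$
is bijective.

Now let $L\subset N|_C$. Its restriction to $\overline C_h$ extends to a subobject of $N|_U$. By (F2), this extends further to a subobject $L'\subset N$. The subobjects $L'|_C$ and $L$ agree on the dense open subset $\overline C_h$ of $C$, so they are equal by (F1).

Thus $\mathrm{Sub}(N)\to\mathrm{Sub}(N|_C)$ is surjective. It is injective by (F1). ∎

**Proof of Corollary B.** If $\dim X=1$, take $C=X$. So let $n=\dim X\ge2$.

Suppose first that $X$ is quasi-projective. Choose a normal projective compactification $\overline X\subset\mathbb P^\ell_k$. Since $k$ is perfect, its non-smooth locus $\Sigma$ has dimension at most $n-2$.

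Choose forms $g_1,\dots,g_{n-1}$ successively, with degrees above the bound of Theorem A. We require the following of $g_i$:

- it vanishes on $S$;
- its zero locus meets $(\overline X\setminus\Sigma)\cap V(g_1,\dots,g_{i-1})$ transversally;
- it vanishes on no irreducible component of $\Sigma\cap V(g_1,\dots,g_{i-1})$.

Such forms exist in all large degrees. For infinite $k$, this is Bertini's theorem. For finite $k$, it is Poonen's Bertini theorem with prescribed restriction to a finite subscheme [Po, Thm. 1.2]. One prescribes the first-order jet of $g_i$ at $S$, and a nonzero value at one closed point of each component to be avoided.

The resulting curve $\overline C$ misses $\Sigma$, is smooth, and contains $S$. It is geometrically connected by the connectedness theorem. Theorem A now applies to $C=\overline C\cap X$.

For general $X$, the Jouanolou–Thomason device [We, Prop. 4.4] gives a torsor $X'\to X$ under a vector bundle, with $X'$ affine. The variety $X'$ is smooth and geometrically connected. The points of $S$ lift to $X'$ with the same residue fields.

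The torsor has a section over a dense affine open subset $U\subset X$. So for $N\in\mathrm{Isoc}^\dagger(X)$ we obtain maps
$$\mathrm{Sub}(N)\to\mathrm{Sub}(N|_{X'})\to\mathrm{Sub}(N|_U).$$
Both are injective by (F1), and the composite is surjective by (F2). Hence the first map is bijective. It now suffices to apply the quasi-projective case to $X'$ and $M|_{X'}$.

The last assertion of the corollary follows from Lemma 2.1. ∎

**Proof of Theorem C.** Isocrystals on $Y$ depend only on $Y_{\mathrm{red}}$. A multiple of an ample divisor is a hyperplane section in some projective embedding. So we may assume that $Y$ is an intersection of $X$ with hypersurfaces.

Cut $Y$ by further hypersurfaces to get a complete intersection curve $\overline C\subset Y$. Choose a form $h$ that vanishes on no irreducible component of $\overline C$.

Let $N$ be a convergent isocrystal on $X$. Since $X$ is proper, this is the same as an overconvergent one. Let $L\subset N|_{\overline C}$. By Proposition 4.2(ii) and (F2), there is a subobject $L'\subset N$ that agrees with $L$ on $\overline C_h$. By (F1), it agrees with $L$ on $\overline C$. So the composite
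$$\mathrm{Sub}(N)\to\mathrm{Sub}(N|_Y)\to\mathrm{Sub}(N|_{\overline C})$$
is surjective. Both maps are injective by (F1), since $X$ and $Y$ are connected. Hence the first map is bijective. ∎

## 7. Two examples

### 7.1. The degree bound is sharp

Suppose that $K$ contains an element $\varpi$ with $\varpi^{p-1}=-p$. On $\mathbb A^2$, with coordinates $u,v$, let $M$ be the rank one Dwork isocrystal with connection $d+\varpi\,d(u^{p-1})$.

Its Taylor series is $\exp\big(\varpi(u'^{\,p-1}-u^{p-1})\big)$. This converges for $|u|\le s$ and $|u'-u|<s^{2-p}$. Hence $\beta(M)\le p-2$. The isocrystal $M$ is nontrivial, because $\exp(-\varpi u^{p-1})$ has radius of convergence exactly $1$.

The projective closure of the curve $v^p-v=u^{p-1}$ is a smooth plane curve of degree $p$. On the affine curve, $M$ is trivialized by Dwork's overconvergent function $\exp(\varpi(v-v^p))$. So this curve does not preserve the monodromy of $M$.

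Theorem A then forces $\beta(M)=p-2$. Thus the conclusion of Theorem A can fail in degree exactly $\beta(M)+2$.

### 7.2. Overconvergence cannot be dropped

The following construction is in the spirit of the examples of Esnault and Langer for stratified bundles [EL].

**Proposition 7.1.** *Let $k$ be finite or countable. There is a nontrivial convergent isocrystal of rank $2$ on $\mathbb A^2_k$ whose pullback to every irreducible curve is trivial.*

*Proof.* Let $q_1=u,q_2,q_3,\dots\in V[u,v]$ be lifts of all the irreducible polynomials of $k[u,v]$. Put $Q_j=q_1\cdots q_j$. Choose positive integers $n_j$ with $p^{2j}\mid n_j$ and $n_{j+1}>n_j\deg Q_j$. Set
$$\Psi=\sum_{j\ge1}p^{-j}Q_j^{n_j}\in K[[u,v]].$$
Different terms of this sum have no monomial in common, and each $Q_j$ has Gauss norm $1$. So the coefficients of $\Psi$ are unbounded. On the other hand, the closed form
$$\omega=d\Psi=\sum_j p^{-j}n_jQ_j^{n_j-1}\,dQ_j$$
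has coefficients in $V\langle u,v\rangle$.

Define a connection on $K\langle u,v\rangle^2$ by $\nabla e_1=0$ and $\nabla e_2=\omega e_1$. Its Taylor coefficients are the functions $\partial^I\Psi/I!$ for $I\ne0$. If $I_i\neq0$, such a coefficient lies in $I_i^{-1}V\langle u,v\rangle$. Their norms therefore grow at most polynomially in $|I|$, and the connection is convergent. It is nontrivial, because $\omega$ has no primitive in $K\langle u,v\rangle$.

On the tube of $V(q_i)\subset\mathbb A^2_k$, we have $|Q_j|\le|q_i|<1$ for all $j\ge i$. The series $\sum_j p^{-j}Q_j^{n_j}$ therefore converges on this tube to a primitive of $\omega$. So the isocrystal is trivial on $V(q_i)$. The image of any irreducible curve in $\mathbb A^2_k$ lies in some $V(q_i)$. ∎
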